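\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newcommand{\ps}{\oplus}
\newcommand{\ns}{\ominus}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bT}{\mathbf T}
\newcommand{\bM}{\mathbf M}
\newcommand{\sz}{\mathsf z}
\newcommand{\SLE}{\mathrm{SLE}_6}
\newcommand{\CLE}{\mathrm{CLE}_6}

\title{\bf High temperature Ising triangulations converge to the Brownian sphere decorated by $\CLE$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random triangulations of the sphere weighted by an Ising model on their vertices. In the whole high temperature phase $0<\nu<1+1/\sqrt7$, which contains the antiferromagnetic regime, we prove that the triangulation and all its spin interfaces converge jointly to the Brownian sphere decorated by an independent nested $\CLE$. This proves the high temperature case of a conjecture stated by Albenque and M\'enard.

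The proof rests on an exact reduction to independent percolation. The frustrated edges have a giant connected component, which is a regular critical bipartite Boltzmann map, and the spin interfaces are the loops of a self-dual percolation on its faces. We show that this percolation converges to $\CLE$ for every regular critical weight sequence, and that distances in the triangulation and in the component are asymptotically proportional.

\medskip
\noindent{\bf MSC Classification:} 05A15, 60D05, 60J67, 60K35, 82B20.
\end{abstract}

\tableofcontents

\section{Introduction}

Large uniform planar maps converge to the Brownian sphere, by theorems of Le Gall \cite{LG} and Miermont \cite{Mie}. Miller and Sheffield \cite{MS} identified this space with the $\sqrt{8/3}$-Liouville quantum gravity (LQG) sphere, which gives it a conformal structure. Weighting the maps by a model of statistical mechanics should not change the limit unless that model is critical. The standard example is the Ising model on triangulations, solved by Boulatov and Kazakov \cite{BK}. Its weight $\nu$ per monochromatic edge has the critical value $\nu_c=1+1/\sqrt7$.

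The local limit of this model was constructed by Albenque, M\'enard and Schaeffer \cite{AMS}. Chen and Turunen \cite{CT} studied interfaces in the version with spins on faces. Albenque and M\'enard \cite{AM} proved that for every $\nu<\nu_c$ the spin clusters have the volume exponents, perimeter exponents and looptree limit of critical percolation. In their Section 1.4 they state the conjecture that in this phase the scaling limit is a $\sqrt{8/3}$-LQG surface carrying an independent $\CLE$. This is the random lattice form of the prediction that high temperature Ising interfaces belong to the universality class of percolation, see \cite{BCM,Feng}.

The case of independent spins, $\nu=1$, is understood through the work of Gwynne and Miller \cite{GMperc} on one interface, and of Bernardi, Holden and Sun \cite{BHS}, Gwynne, Holden and Sun \cite{GHS} and Holden and Sun \cite{HS} on all loops. Mourichoux and Riera \cite{MR} study limits of other peeling explorations. The recent preprint \cite{OAI} obtains decorated limits of Fortuin--Kasteleyn maps at their critical point. None of these results covers the present model for $\nu\ne1$. In this paper we prove the conjecture for all $0<\nu<\nu_c$.

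\subsection{Models studied in this work}

Triangulations are rooted and may have loops and multiple edges. The \emph{size} $|\mathfrak t|$ of a triangulation of the sphere is one third of its number of edges. Each vertex has a spin $\ps$ or $\ns$. An edge is \emph{monochromatic} if its endpoints have the same spin, and \emph{frustrated} otherwise. We let $\bT_n^\nu$ be a triangulation of size $n$ with spins, drawn with probability proportional to $\nu^{\#\text{monochromatic edges}}$. In \cite{AM} the root edge is conditioned to be $\ps\ps$. Lemma \ref{lem:root} shows that this does not affect the limit.

Every triangle has zero or two frustrated sides. The duals of the frustrated edges therefore form disjoint loops, the \emph{interfaces}. We draw a loop in the metric graph through the midpoints of the edges that it crosses.

A \emph{decorated space} is a compact metric space with a finite measure and a collection of unoriented loops. Two decorated spaces are $\eps$-close if they embed isometrically in a common space so that:
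\begin{itemize}
\item the Hausdorff and Prokhorov distances are at most $\eps$;
\item there is a partial matching of the loops in which matched loops are at uniform distance at most $\eps$ up to reparametrization, and unmatched loops have diameter at most $\eps$.
\end{itemize}
This is a matching version of the topology of \cite{GHS}.

\subsection{Main results}

\paragraph{Ising triangulations.} Let $(\mathcal S,d,\mu)$ be the unit area Brownian sphere, viewed as a $\sqrt{8/3}$-LQG sphere. Let $\Gamma$ be a nested whole-plane $\CLE$ independent of the field.

\begin{theo}\label{th:main}
Fix $0<\nu<\nu_c$. Let $d_n$ be the graph distance of $\bT_n^\nu$, $\mu_n$ the uniform probability measure on its vertices and $\Gamma_n$ the collection of its interfaces. There is a constant $C(\nu)>0$ such that
\[
\big(\bT_n^\nu,\ C(\nu)\,n^{-1/4}d_n,\ \mu_n,\ \Gamma_n\big)\xrightarrow[n\to\infty]{}(\mathcal S,d,\mu,\Gamma)
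\]
in distribution, as decorated spaces.
\end{theo}

\paragraph{Percolation on Boltzmann maps.} Take a bipartite planar map whose two vertex classes are coloured $\ps$ and $\ns$. Colour each face $\ps$ or $\ns$ by an independent fair coin, and let a face connect its vertices of its own colour. We call this \emph{hyperedge percolation}. In each face, join the midpoints of the two sides around every corner of the opposite colour. These arcs form the \emph{percolation loops}. On quadrangulations this model is critical bond percolation on general maps, through Tutte's bijection.

\begin{theo}\label{th:perco}
Let $\mathbf q$ be a regular critical bipartite weight sequence and $\bM_p$ the $\mathbf q$-Boltzmann disk of perimeter $2p$, with its outer face coloured $\ps$. Divide distances by a suitable multiple of $p^{1/2}$, and the counting measure on edges by a suitable multiple of $p^2$. Then $\bM_p$ and its percolation loops converge in distribution to the free Brownian disk of perimeter $1$ decorated by an independent nested $\CLE$.
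\end{theo}

\subsection{General strategy and organization of the paper}

\paragraph{The frustrated gasket.} Gasket decompositions \cite{BBG,BeCuMie,AM} usually keep a spin cluster, which has macroscopic faces when $\nu<\nu_c$. In Section \ref{sec:enum} we keep a connected component of \emph{frustrated} edges instead. It is a bipartite Boltzmann map, and the interfaces that meet it are exactly its percolation loops. We enumerate triangulations with alternating boundary spins, starting from the parametrization of \cite{AM}, and deduce that this map is regular critical. Other alternating boundary problems are solved in \cite{BC,BCE}.

\paragraph{Identification of the interfaces.} In Section \ref{sec:perco} we follow an interface by peeling, as in \cite{AC,GMperc}. In place of the characterization of $\SLE$ used in \cite{GMperc}, we build a $1$-Lipschitz map from the $\SLE$-decorated Brownian disk onto any subsequential limit. Both spaces are Brownian disks, so this map is an isometry. Turning an inequality into an equality by comparing laws is a device familiar from \cite{LG,BM}. The loops are then recovered by the iteration of Camia and Newman \cite{CN}.

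\paragraph{Distances.} Section \ref{sec:dist} compares the distances in the gasket and in the triangulation. It follows the point-to-line subadditivity of Curien and Le Gall \cite{CLG}, see also \cite{Leh}. Their skeleton decomposition is not available for general face degrees, and we use slices instead. Section \ref{sec:final} proves Theorem \ref{th:main}.

\subsection{Perspectives}

We do not treat $\nu\ge\nu_c$, where \cite{AM} predicts different limits. The conformal structure in Theorem \ref{th:main} is that of the limit, and we make no claim about discrete conformal embeddings.

\section{Preliminaries}\label{sec:prelim}

We write $O(r^{-\infty})$ for a quantity that decays faster than every power of $r$.

\subsection{Boltzmann maps}

The facts of this subsection can be found in \cite{MM,Budd,Cur}. Let $\mathbf q=(q_k)_{k\ge1}$, and give weight $q_k$ to each inner face of degree $2k$. Let $w_p$ be the total weight of rooted bipartite maps whose outer face has degree $2p$, with $w_0=1$. The boundary need not be simple. Let $w_p^\bullet$ be the same sum with a marked vertex. If the $w_p$ are finite, $\mathbf q$ is \emph{admissible}, and normalizing defines the \emph{Boltzmann disk} $\bM_p$ and its pointed version.

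Put $\psi(r)=r-\sum_k q_k\binom{2k-1}{k}r^k$, and let $\sz$ be the smallest positive solution of $\psi(\sz)=1$. Then
\begin{equation}\label{eq:wp}
w_p^\bullet=\binom{2p}{p}\sz^p,\qquad w_p=\binom{2p}{p}\int_0^{\sz}r^p\psi'(r)\,dr .
\end{equation}
The probability distribution $\pi(0)=1/\sz$, $\pi(k)=q_k\binom{2k-1}{k}\sz^{k-1}$ has mean $1-\psi'(\sz)$. The sequence $\mathbf q$ is \emph{regular critical} if this mean is $1$ and $\pi$ has an exponential moment. We assume this in the rest of the section. Then $w_p\sim C(4\sz)^pp^{-5/2}$. Differentiating $w_p$ in $q_k$ shows that the mean number of inner faces of degree $2k$ in $\bM_p$ is
\begin{equation}\label{eq:faces}
n_p(k)=\sz\,\pi(k)\,\frac{w_p^\bullet}{w_p}\,\frac{p}{p+k},\qquad\text{where}\quad \frac{w_p^\bullet}{w_p}\asymp p^2 .
\end{equation}

During a peeling exploration, the unexplored holes contain independent Boltzmann disks. Peeling a side of a hole of half-perimeter $p$ reveals a face of degree $2k$ with probability $q_kw_{p+k-1}/w_p$. With probability $w_jw_{p-1-j}/w_p$ it glues this side to a given other side, leaving holes of half-perimeters $j$ and $p-1-j$. The numbers
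\[
\theta(k-1)=q_k(4\sz)^{k-1}\quad(k\ge1),\qquad \theta(-j-1)=2w_j(4\sz)^{-j-1}\quad(j\ge0)
\]
form a centred probability distribution on $\mathbb Z$.

\subsection{Slices}

We use the slice decomposition of Bouttier and Guitter \cite{BG,Bou}. A \emph{slice} is a map bounded by a \emph{base} edge and by two geodesic sides, which join the endpoints of the base to an \emph{apex}. The sides meet only at the apex, and the right side is the only geodesic between its endpoints. Vertices are labelled by their distance to the apex plus a constant. The base descends from a label $h$, the \emph{top} of the slice, to $h-1$. The \emph{depth} is the top minus the label of the apex.

A \emph{floor} is a path with steps $\pm1$ that carries a slice on each down step. We glue these slices side by side so that labels match. A descending geodesic, called a \emph{ray}, then starts from each vertex of the floor. We prolong rays formally below the apex. Two rays coincide from the lowest label found between them downwards.

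A \emph{Boltzmann slice} is reduced to its base with probability $\pi(0)$. With probability $\pi(k)$ its base bounds a face of degree $2k$. The other sides of this face form a uniform path with $k$ down steps and $k-1$ up steps, which is the floor of $k$ independent Boltzmann slices. A slice is thus a Galton--Watson tree, whose nodes are slices labelled by their tops.

Gluing $p$ independent slices cyclically along a uniform bridge gives the pointed disk. Nodes, leaves and internal nodes correspond to edges, unmarked vertices and inner faces. For $p=1$ and a non-trivial slice, collapsing the outer face gives the \emph{pointed sphere}, whose law we denote by $\PP^\bullet$. Its root vertex $v_0$ has label $0$, its marked vertex $v_*$ is the apex, and its depth is $d(v_0,v_*)$.

By symmetry of the floor, the labels of the children of a node are centred on average. The following properties are standard, see \cite{MM,ABA,ADJ,Mar}.
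\begin{itemize}
\item[(S1)] In a slice with top $0$, the mean number of nodes of generation $g$ with label $j$ is $\PP(S_g=j)$. Here $S$ is a centred aperiodic random walk whose steps have an exponential moment.
\item[(S2)] The probability of having at least $m$ nodes is $\sim Cm^{-1/2}$. Given $m$ nodes, the \L ukasiewicz path and the labels in depth-first order converge, at scales $m^{1/2}$ and $m^{1/4}$, to a Brownian excursion and the associated snake. The numbers of nodes with $k$ children satisfy a functional law of large numbers in this order, and have mean $O(m\pi(k))$.
\item[(S3)] The probability that the depth is at least $r$ is $\sim Cr^{-2}$. The probability that some label has modulus at least $r$ is $O(r^{-2})$. The probability that there are at most $m$ nodes and some label has modulus at least $m^{1/4+\eps}$ is $O(m^{-\infty})$.
\end{itemize}

\subsection{Brownian surfaces and their decorations}

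At \emph{scale} $N$ we divide half-perimeters by $N^2$, distances by $c_1N$ and edge counts by $c_2N^4$, for suitable constants $c_1,c_2$. We use the following results.

\begin{itemize}
\item[(C0)] If $p/N^2\to\ell>0$, then $\bM_p$ with its edge measure and boundary curve converges at scale $N$ to the free Brownian disk of perimeter $\ell$. The same holds for pointed disks. This is \cite[Theorem 8]{BM}. The proof there gives uniform convergence of distances in the contour parametrization, hence convergence of the measure and of the boundary curve, as explained in \cite{GMhp}.

\item[(C1)] The free Brownian disk is the free $\sqrt{8/3}$-LQG disk, with its area and boundary length measures \cite{MS}, see also \cite[Section 3.3]{GHS}. Its area is $\ell^2$ times a variable with tail exponent $3/2$, and its measure has full support. Its metric extends a length metric on the open disk. On compact subsets of the open disk, the Euclidean distance is bounded by a constant times a positive power of this metric. Almost surely, for small $r$, all balls of radius $r$ have mass at most $r^{4-\eps}$. Finally, with probability $1-O(s^\infty)$ as $s\to0$, all boundary arcs of length at most $s$ have diameter at most $s^{1/2-\eps}$. This holds uniformly for bounded $\ell$, for pointed and unpointed disks. See \cite[Lemmas 3.2 and 3.3]{GMglue} for the last two estimates.

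\item[(C2)] Let $\eta'$ be an independent chordal $\SLE$ on the free disk, in quantum natural time, with lifetime $t_\infty$. Let $Z=(L,R)$ be the left and right boundary lengths of the component containing the target. By \cite[Theorems 1.1 and 1.2]{GMdisk}, $Z$ tends to $0$ at $t_\infty$. On $\{u<t_\infty\}$, the law of $Z|_{[0,u]}$ has density
\[
\Big(\frac{L_u+R_u}{L_0+R_0}\Big)^{-5/2}\mathbf 1_{\{L,R>0\text{ on }[0,u]\}}
\]
with respect to two independent $3/2$-stable processes with negative jumps. Given $Z|_{[0,u]}$, the component of the target and the bubbles cut off at the jumps are, for their internal metrics, independent free disks with the perimeters prescribed by $Z$. The bubbles carry all the mass. If $\eta'(s)=\eta'(t)$ with $s<t$, then $L_s=L_t=\inf_{[s,t]}L$, or the same holds for $R$ \cite[Section 2.3.3]{GMperc}. An interior Euclidean ball of radius $s$ is hit with probability $O(s^{1/4})$ \cite{Bef}.

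\item[(C3)] Nested $\CLE$ in a domain can be sampled as follows \cite{CN}, see also \cite[Section 2.4]{HS}. Run a chordal $\SLE$. Close each of its excursions away from the right boundary arc by an independent $\SLE$ in the bubble between the excursion and that arc. Put independent copies of $\CLE$ in all remaining components. Moreover, the loops of a whole-plane $\CLE$ contained in a simply connected domain have the law of the loops of a $\CLE$ in that domain which do not touch its boundary.

\item[(C4)] Run an independent whole-plane $\SLE$ between the marked points of the doubly marked $\sqrt{8/3}$-LQG sphere. Stop it when the boundary length of the component of the target first equals $\eps$. This component is then a free pointed disk of perimeter $\eps$ \cite[Theorem 1.2 and Section 6]{MSsph}.
\end{itemize}

\begin{rema}[Surgery]\label{rem:surgery}
Suppose that two decorated maps coincide outside sets which, together with their frontiers, have diameter and mass at most $\delta$. Suppose also that, in the first map, no loop of diameter larger than $\delta'$ comes within distance $\delta$ of the modified set. Then the two maps are $O(\delta+\delta')$-close. Indeed, distances change by $O(\delta)$. A large loop of the second map entering the modified set would contain a large arc outside that set, and this arc would belong to a large loop of the first map.
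\end{rema}

\section{Enumerative results}\label{sec:enum}

Fix $0<\nu<\nu_c$. Let $t_\nu$ be the critical weight per edge, and put
\[
a=(\nu t_\nu)^{3/2},\qquad b=(\nu t_\nu^3)^{1/2},\qquad\text{so that}\quad a=\nu b .
\]
We give weight $a$ to monochromatic triangles and weight $b$ to the others. On the sphere, this is the same as weight $t_\nu$ per edge and $\nu$ per monochromatic edge.

Let $\PP$ be the resulting probability measure on triangulations $\bT$ of the sphere rooted at a frustrated edge oriented from $\ps$ to $\ns$. By the main enumerative theorem of \cite{AMS},
\begin{equation}\label{eq:Zn}
\PP(|\bT|=n)\sim\kappa\, n^{-5/2}\qquad\text{for some }\kappa>0 .
\end{equation}

\subsection{Decomposition along a frustrated component}

Let $w_p$ be the total weight of triangulations with a boundary of length $2p$, not necessarily simple, whose spins alternate starting from $\ps$. We will see that it is finite. We write $\bT_p$ for the corresponding random triangulation, and $\bM_p$ for the connected component of its boundary in the graph of frustrated edges.

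A \emph{thick $k$-gon} is a triangulation with a simple $\ps$ boundary of length $k$ that no frustrated edge touches. A single edge counts as a thick $2$-gon. Let $\Theta_k$ be their total weight, and set
\[
q_k=2\,b^k\,\Theta_k .
\]

\begin{prop}\label{prop:gasket}
The map $\bM_p$ is a $\mathbf q$-Boltzmann disk, with partition function $w_p$. Given $\bM_p$, its faces are filled independently. Each filling determines a colour for its face, and these colours are independent and fair. Inside the inner faces, the interfaces that cross edges of $\bM_p$ follow the arcs of hyperedge percolation. Every other interface lies inside one filling.
\end{prop}

\begin{proof}
Cut open a face of degree $2k$ of $\bM_p$. It is filled by a triangulation of a simple polygon with alternating spins, in which no inner frustrated edge touches the boundary. Conversely, every such filling is allowed.

The triangle behind a side of the polygon has a second frustrated side, which must also be a side of the polygon. This triangle is therefore an \emph{ear}, bounded by two consecutive sides. The ears match the sides in consecutive pairs, so they sit either at all the $\ns$ corners or at all the $\ps$ corners. We colour the face $\ps$ in the first case and $\ns$ in the second. Removing the ears leaves a thick $k$-gon or its spin flip. Each colour thus has weight $b^k\Theta_k$. An interface that enters an ear through one side leaves it through the other.
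\end{proof}

The \emph{collar} of a thick polygon is the set of monochromatic triangles that can be reached from its boundary through monochromatic triangles. Each remaining piece, called a \emph{child}, is a triangulation with an alternating boundary of some length $2l$, surrounded by $l$ ears. Given the collar, the children are independent copies of the $\bT_l$. If the collar of a thick $k$-gon has $s$ triangles, then $k\le s+2$, and the half-perimeters of the children add up to at most $3s$.

Removing the triangle behind the root edge gives
\begin{equation}\label{eq:thick}
\Theta_k=\mathbf 1_{k=2}+a\sum_{i+j=k+1}\Theta_i\Theta_j+a\sum_{l\ge0}b^lw_l\,\Theta_{k+l+1}.
\end{equation}
The first sum corresponds to a third vertex on the boundary. In the second sum the third vertex is inner. It either meets no frustrated edge ($l=0$), or lies on a child of half-perimeter $l$, which we remove with its ears. In each case exactly one triangle of the collar is removed.

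\subsection{Triangulations with an alternating boundary}

The notation of this subsection is local to it. By \cite[Proposition 2.2]{AM}, we have $\nu=3U(1-U)/(1-3U+3U^2)$ for some $U$ with $0<U<(5-\sqrt7)/9$. Put
\[
\alpha=(1-U)(1-3U),\qquad \beta=U(2-3U),\qquad e=\alpha-\beta,\qquad \omega=\frac{2-3U}{24(1-U)} .
\]
The condition $\nu<\nu_c$ enters through the inequality
\begin{equation}\label{eq:HT}
2\alpha-\beta=9U^2-10U+2>0 .
\end{equation}

\begin{prop}\label{prop:W}
Let $\tau_1,\tau_2$ be the roots of $\tau(2\alpha+\beta-\beta\tau)=\omega(3\alpha+\beta)\,x$, and let $g(\tau)=\tau(1-1/\tau)^{3/2}$. Then
\begin{equation}\label{eq:W}
W(x):=\sum_{p\ge0}w_px^{-p-1}=1-\frac1\nu+4\omega\big(g(\tau_1)+g(\tau_2)\big).
\end{equation}
Consequently, with $x_0=2\alpha/(\omega(3\alpha+\beta))$, we have
\begin{equation}\label{eq:Wcons}
w_p\sim Cx_0^pp^{-5/2}\qquad\text{and}\qquad \nu\,\big(1-W(x_0)\big)<1 .
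\end{equation}
\end{prop}

\begin{proof}
Let $H_{i,j}$ be the weight of triangulations whose boundary, not necessarily simple, consists of $i$ sides $\ps\ps$ followed by $2j$ frustrated sides. Removing the last monochromatic side gives
\[
H_{i+1,j}=aH_{i+2,j}+bH_{i,j+1}+\sum_{m=0}^{i-1}H_{m,0}H_{i-1-m,j}.
\]
In particular $b^jH_{i,j}\le H_{i+j,0}$.

The series $\mathcal A(z)=\sum_iH_{i,0}z^{-i-1}$ equals $z^{-1}Q^+(\nu,t_\nu,t_\nu/(bz))$ in the notation of \cite{AM}, and it converges for large $|z|$. Hence $w_p=H_{0,p}$ is finite, and $H=\sum H_{i,j}z^{-i-1}x^{-j-1}$ converges for large $|z|$ and $|x|$. With $W_1(x)=\sum_jH_{1,j}x^{-j-1}$, the recursion reads
\[
\big(z-az^2-\mathcal A(z)-bx\big)H=(1-az)W(x)-aW_1(x)-b\mathcal A(z).
\]
For large $|x|$, the first factor has two distinct large roots $z_1,z_2$, and the right side vanishes at both. Subtract these two relations, and use $\mathcal A(z_1)-\mathcal A(z_2)=(z_1-z_2)(1-az_1-az_2)$. This gives
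\begin{equation}\label{eq:kernel}
W(x)=b(z_1+z_2)-1/\nu .
\end{equation}

We now specialize the rational parametrization of \cite[Proposition 2.1 and Theorem 3.1]{AM} to $t=t_\nu$, and substitute $V=(1-\zeta)/(1+\zeta)$. We obtain
\[
\nu=\frac{1-e}{1+e},\qquad b^2=\frac{4\omega^2(3\alpha+\beta)}{1+e},
\]
and, for $\zeta$ near $1$,
\[
bz=\frac12+\frac{4\omega\zeta^3}{1-\zeta^2},\qquad
b\mathcal A(z)=\frac{4\omega}{1+e}\Big(\alpha(1-\zeta^2)-e\,\zeta^2\,\frac{1-\zeta}{1+\zeta}\Big).
\]
Put $s=\zeta^2$ and $\tau=1/(1-s)$. Using $\beta=4\omega(1-e)$ and $1+3e=48\omega\alpha$, we find
\[
\frac{1+e}{4\omega}\,b\big(z-az^2-\mathcal A(z)\big)
=\alpha(2+s)+\frac{es(1+s)}{1-s}-\frac{\beta s^3}{(1-s)^2}
=\tau(2\alpha+\beta-\beta\tau).
\]
So $z_1,z_2$ correspond to $\tau_1,\tau_2$. Since $bz=\frac12+4\omega g(\tau)$, formula \eqref{eq:kernel} becomes \eqref{eq:W}.

The function $g$ is analytic off $[0,1]$. By \eqref{eq:HT}, the polynomial $\tau(2\alpha+\beta-\beta\tau)$ is increasing on $[0,1]$. Therefore the symmetric expression \eqref{eq:W} is analytic off $[0,x_0]$. At $x_0$ the roots are $1$ and $2\alpha/\beta>1$, and both are simple. Thus $W$ has a singularity of type $(x-x_0)^{3/2}$ there, and the transfer theorem gives the asymptotics of $w_p$. Finally,
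\[
1-\nu+\nu W(x_0)=4\nu\omega\, g(2\alpha/\beta)>0 .\qedhere
\]
\end{proof}

\subsection{Regular criticality}

\begin{prop}\label{prop:regular}
The sequence $\mathbf q$ is regular critical. Moreover, choose $k\ge1$ with probability proportional to $\pi(k)$ and fill a face of degree $2k$. Then the number of triangles in the collar has an exponential moment.
\end{prop}

We call such a random filling a \emph{typical filling}, and denote it by $F$.

\begin{proof}
By \eqref{eq:wp} and \eqref{eq:Wcons}, we have $4\sz=x_0$. If $\psi'(\sz)$ were positive, \eqref{eq:wp} would give $w_p\ge cx_0^pp^{-3/2}$. Hence $\pi$ has mean $1$.

Divide Tutte's equation $w_{p+1}=\sum_{i=0}^pw_iw_{p-i}+\sum_kq_kw_{p+k}$ by $w_{p+1}$, and let $p\to\infty$. Fatou's lemma gives $\sum_kq_kx_0^{k-1}\le1-2W(x_0)$. Put
\[
u=bx_0,\qquad \Theta=\sum_k\Theta_ku^{k-1},\qquad \widetilde W=W(x_0)/b .
\]
Then, by \eqref{eq:Wcons},
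\begin{equation}\label{eq:stable}
2a\Theta+a\widetilde W=\nu\sum_kq_kx_0^{k-1}+\nu W(x_0)\le\nu\big(1-W(x_0)\big)<1 .
\end{equation}
Summing \eqref{eq:thick} gives
\[
\Theta=u+a\big(\Theta^2+\widetilde W\Theta-\Xi\big),\qquad\text{where}\quad
\Xi=\sum_{l\ge0}b^lw_l\sum_{m\le l+1}\Theta_mu^{m-l-2}.
\]
Now restrict to collars with at most $s$ triangles, and give each collar triangle an extra weight $\vartheta\ge1$. Write $\Theta^{(s)}_\vartheta$ and $\Xi^{(s)}_\vartheta$ for the corresponding sums. Both increase with $s$ and $\vartheta$, and the same decomposition gives
\[
\Theta^{(s+1)}_\vartheta\le u+a\vartheta\Big(\big(\Theta^{(s)}_\vartheta\big)^2+\widetilde W\Theta^{(s)}_\vartheta-\Xi^{(s)}_\vartheta\Big).
\]
By \eqref{eq:stable}, some $y>\Theta$ satisfies $u+a(y^2+\widetilde Wy-\Xi)<y$. Choose $s_0$ large, and then $\vartheta>1$ close to $1$, so that
\[
u+a\vartheta\big(y^2+\widetilde Wy-\Xi_1^{(s_0)}\big)<y\qquad\text{and}\qquad\Theta_\vartheta^{(s_0)}\le y .
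\]
By induction, $\Theta^{(s)}_\vartheta\le y$ for all $s$. Since $\pi(k)\le Cq_kx_0^k$, the size of the collar has an exponential moment. So does $k$, which exceeds it by at most $2$.
\end{proof}

\subsection{Nested components}

\begin{prop}\label{prop:nested}
The following estimates hold.
\begin{itemize}
\item[(i)] The number of triangles $\#F$ of a typical filling has finite mean.
\item[(ii)] The diameter of $F$ exceeds $r$ with probability $O(r^{-5})$.
\item[(iii)] Under $\PP$, the probability that $|\bT|\ge n$ and that no frustrated component has more than $\eps n$ edges is at most $C\eps^{1/2}n^{-3/2}$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Under $\PP$, the root face of the root component has degree $2k$ with probability proportional to $q_kw_k\asymp\pi(k)k^{-2}$. By \eqref{eq:Zn}, $\EE[k^{-2}(\#F)^{5/4}]<\infty$. Since $\EE[k^8]<\infty$, H\"older's inequality gives (i).

\smallskip
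Before proving the other two points, we show that nesting decays geometrically. For a nonnegative function $f$, let $\mathcal Kf(p)$ be the mean of $\sum f(l)$ over the children of all the fillings of $\bM_p$, where $l$ is the half-perimeter of the child. By \eqref{eq:faces} and Proposition \ref{prop:regular}, $\mathcal Kf(p)\le C_fp^2$ whenever $f$ has polynomial growth.

Let $v(p)$ be the mean number of triangles of $\bT_p$. By \eqref{eq:faces} and (i), $v(p)\le Cp^2$. The difference $v(p)-\mathcal Kv(p)$ is the mean number of triangles outside the children, which is at least $n_p(1)\ge cp^2$. Hence $v(p)\asymp p^2$ and $\mathcal Kv\le(1-c')v$ for some $c'>0$. For $f$ of polynomial growth we obtain
\begin{equation}\label{eq:contr}
\mathcal K^jf(p)\le C_f(1-c')^jp^2,\qquad j\ge1 .
\end{equation}

(ii) The law of $\bM_p$ has density $O(p^2/|V|)$ with respect to the pointed law, and the pointed disk is a forest of $p$ trees. In this forest, the number of leaves is at least a constant times the number of nodes, up to exponentially small errors. By (S2), $\bM_p$ has more than $m$ edges with probability $O(p^3m^{-3/2})$. Taking $m=r^{11/3}$ and using (S3), we get
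\[
\PP(\operatorname{diam}\bM_p>r)\le Cp^6r^{-11/2}.
\]
By \eqref{eq:contr} and Proposition \ref{prop:regular}, the following hold in $F$ outside an event of probability $O(r^{-5})$:
\begin{itemize}
\item there are at most $\log^2r$ generations of children;
\item every collar has at most $\log^2r$ triangles;
\item every frustrated component has diameter at most $r/\log^3r$.
\end{itemize}
Following a chain of nested components out to the boundary proves (ii).

(iii) Let $Y$ be the number of triangles of $\bT_p$, where we discard every component with more than $m$ edges together with all that is nested in it. Put $y(p)=\EE Y^2$. Let $\Lambda$ be the number of triangles outside the children, plus the sum of $v(l)$ over the children. Conditional independence of the children gives
\[
y\le f+\mathcal Ky,\qquad\text{where}\quad f(p)=\EE\big[\Lambda^2;\ |E(\bM_p)|\le m\big].
\]
Under the pointed law, $\Lambda$ is a sum over the nodes, in depth-first order, of i.i.d.\ variables having all moments. Up to an event of probability $O(j^{-\infty})$, a forest with $j$ nodes therefore has $\Lambda\le Cj$ and $|V|\ge cj$. By (S2),
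\[
f(p)\le Cp^2\Big(1+\EE^\bullet\big[|E|;\,|E|\le m\big]\Big)\le Cp^3m^{1/2}.
\]
Iterate the inequality, first with a bounded number of generations, and use \eqref{eq:contr}. We obtain $y(1)\le Cm^{1/2}$. Markov's inequality with $m=\eps n+1$ gives (iii).
\end{proof}

\section{Percolation on Boltzmann maps (proof of Theorem \ref{th:perco})}\label{sec:perco}

In this section, $\mathbf q$ is any regular critical sequence.

\subsection{Peeling along an interface}

A hole has \emph{Dobrushin boundary conditions} $(L,R)$ if its boundary consists of:
\begin{itemize}
\item an active side and a target side;
\item a left arc of $2L$ sides, paired around the $\ns$ corners;
\item a right arc of $2R$ sides, paired around the $\ps$ corners.
\end{itemize}
Its half-perimeter is $p=L+R+1$. A hole is \emph{wired} if all its sides are paired around corners of one colour. The law of the map inside a hole does not depend on the pairing.

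We follow the path from the active side to the target by peeling the active side. If a $\ps$ face of degree $2k$ is revealed, the path turns around the $\ns$ endpoint of the active side, and $L$ increases by $k-1$. If the active side is glued to side number $2j+1$ of the left arc, a wired \emph{bubble} of half-perimeter $j$ is cut off. The path then continues to the next side of that arc, and $L$ decreases by $j+1$. The two other cases are symmetric. Gluing to the target ends the exploration.

The remaining hole always has Dobrushin boundary conditions. A step $\Delta$ of either coordinate that keeps it nonnegative has probability
\begin{equation}\label{eq:hstep}
\frac12\,\theta(\Delta)\,\frac{w_{p+\Delta}(4\sz)^{-\Delta}}{w_p}.
\end{equation}

Suppose that $(L_0,R_0)/N^2$ has a limit with positive coordinates. Denote by $\eta_N$ the path and by $Z_N$ the process $(L,R)/N^2$, with time divided by a suitable multiple of $N^3$.

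\begin{prop}\label{prop:chordal}
At scale $N$, the disk, the path $\eta_N$, the process $Z_N$, and the bubbles with their maps into the disk converge jointly to the objects of (C2). The bubbles of half-perimeter at most $sN^2$ have uniformly small diameter, in probability, as $N\to\infty$ and then $s\to0$. If the bubbles carry conditionally independent decorations that converge jointly with them, then these decorations can be included in the convergence.
\end{prop}

We prove this proposition in the next three subsections.

\subsection{Subsequential limits}

\paragraph{Boundary lengths.} By \eqref{eq:hstep}, the process $(L,R)$ is an $h$-transform of a random walk killed when it leaves the quadrant. This walk converges to two independent $3/2$-stable processes with negative jumps, and the density converges to that of (C2).

Stop when $L+R$ first falls below $\eps N^2$. In the limit this happens strictly before $t_\infty$, so the limiting stopped density has total mass $1$ and the stopped processes converge. The rest of the exploration takes place in a hole whose diameter and mass are small with $\eps$, by (C0). We may therefore work on compact subintervals of $[0,t_\infty)$.

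By (C0), the bubbles converge to free disks $B_i$ that are independent given $Z$. The hole at each dyadic time $u$ converges to a free disk of perimeter $L_u+R_u$.

A bubble of half-perimeter $j$ has mean size $O(j^2)$, by \eqref{eq:faces}. When $j$ is less than half the current half-perimeter, such a bubble is cut off with probability $O(j^{-5/2})$ per step. Hence, on the time intervals considered,
\begin{equation}\label{eq:small}
\text{the bubbles with }j\le sN^2\text{ have total mean mass }O(s^{1/2}).
\end{equation}
The revealed faces contribute only $O(N^3)$ edges.

\paragraph{A grid.} Fix a small $\eps>0$. For a dyadic $\delta$, call \emph{grid} the set $\delta^3\mathbb N$, and call a jump \emph{large} if its size exceeds $\delta^{2/3}$. By absolute continuity with respect to the stable process, (C1) and the Borel--Cantelli lemma, the following hold almost surely for small $\delta$.
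\begin{itemize}
\item[(G1)] An interval of length $\delta$ contains at most $\delta^{-\eps}$ large jumps. Large jumps are more than $3\delta^3$ apart.
\item[(G2)] Once the large jumps are subtracted, each coordinate oscillates by at most $\delta^{2/3-\eps}$ on every interval of length $\delta$.
\item[(G3)] In the holes at grid times, and in the bubbles of large jumps, all boundary arcs of length at most $4\delta^{2/3-\eps}$ have diameter at most $\delta^{1/3-\eps}$.
\end{itemize}

\paragraph{Equicontinuity.} Consider the time interval between two consecutive grid times. It contains at most one large jump. Let $K$ be the union of the faces revealed, the sides peeled and the other bubbles cut off during this interval. This set is connected and contains the corresponding piece of $\eta_N$.

One can leave $K$ only through the boundary of the initial hole, of the final hole, or of the large bubble. By (G2), the exit vertices lie on a bounded number of arcs of length $O(\delta^{2/3-\eps})$. These arcs surround the two tips and the gluing point of the large jump. By (G3) they have small diameter.

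If a vertex of $K$ is at distance more than $r$ from these arcs, its ball of radius $r$ lies in $K$. By \eqref{eq:small}, the mass of $K$ is small, uniformly over the intervals. By (C0) and full support, the mass of balls of radius $r$ is bounded below in probability. So $K$ lies close to a bounded number of small sets. Being connected, it has small diameter.

This proves that $\eta_N$ is equicontinuous. It also proves the assertion on small bubbles.

\paragraph{The limit.} Along a subsequence we obtain a free Brownian disk $(X,d,\mu)$, a continuous curve $\eta$, and $1$-Lipschitz maps $\iota_i:B_i\to X$. By \eqref{eq:small}, the images of the measures of the $B_i$ add up to $\mu$.

The hole at each dyadic time $u$ also has a $1$-Lipschitz map into $X$. Let $\lambda_u:[0,L_u]\to X$ be the image of its left boundary, parametrized from the target. Then
\begin{equation}\label{eq:consist}
\lambda_u(L_u)=\eta(u),\qquad \lambda_u(x)=\lambda_v(x)\quad\text{for }u<v\text{ and }x\le\inf_{[u,v]}L .
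\end{equation}
The boundary of a bubble cut off on the left at time $t$ is parametrized by $x\in[L_t,L_{t-}]$. Its point $x$ is sent to $\lambda_u(x)$ whenever $u<t$ and $x<\inf_{[u,t)}L$. The same statements hold on the right.

By (C2), we can construct on the same probability space a true $\SLE$-decorated disk $(X',d',\mu',\eta')$ with the same process $Z$ and the same bubbles $B_i$. Any decorations of the bubbles are carried along. Denote the corresponding maps by $\iota_i':B_i\to X'$. This disk also satisfies \eqref{eq:consist} and (G1)--(G3).

\subsection{Regularity of the curves}

\begin{lemm}\label{lem:reg}
Both $\eta$ and $\eta'$ are locally H\"older continuous on $[0,t_\infty)$, with every exponent less than $1/3$. If $u$ is dyadic and $L_t$ is the infimum of $L$ between $t$ and $u$, then $\eta(t)=\lambda_u(L_t)$. The same holds on the right, and for $\eta'$.
\end{lemm}

\begin{proof}
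Let $u<v$ be grid times with $v-u\le\delta$, and suppose that one coordinate, say $L$, has no large jump between them. Join $\eta(u)$ and $\eta(v)$ to the common point $\lambda_u(\inf_{[u,v]}L)=\lambda_v(\inf_{[u,v]}L)$. By (G2) and (G3),
\[
d(\eta(u),\eta(v))\le2\delta^{1/3-\eps}.
\]
By (G1), each interval $[i\delta,(i+1)\delta]$ splits into $O(\delta^{-\eps})$ intervals of this kind. Indeed, a grid cell containing a large jump of one coordinate has no large jump of the other. Dyadic chaining gives the H\"older bound.

For the second assertion, we choose a grid time $v$ within $\delta^3$ of $t$. If $t<u$, take the first one after $t$. If $t>u$, take one that is not separated from $t$ by a large jump, which is possible by (G1). In both cases, $L_v$ and the infimum $m$ of $L$ between $u$ and $v$ are within $\delta^{2/3-\eps}$ of $L_t$. Hence $\eta(v)$ is within $\delta^{1/3-\eps}$ of $\lambda_v(m)=\lambda_u(m)$. Let $\delta\to0$.
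\end{proof}

Together with (C2) and the description of the bubble boundaries, the lemma has two consequences:
\begin{equation}\label{eq:welld}
\eta'(s)=\eta'(t)\ \Rightarrow\ \eta(s)=\eta(t),\qquad\quad
\iota_i'(y)=\eta'(s)\ \Rightarrow\ \iota_i(y)=\eta(s).
\end{equation}
The second one holds for $y\in\partial B_i$ such that $\iota'_i(y)$ is interior to $X'$. To see it, suppose that $y$ has coordinate $x$ on a left bubble cut off at time $t$. Let $s'$ be the last time before $t$ at which $L\le x$. It exists because $\iota_i'(y)$ is interior, and $L_{s'}=x$ because $L$ has no positive jumps. The lemma gives $\iota_i(y)=\eta(s')$ and $\iota'_i(y)=\eta'(s')$, and we conclude by the first implication. The endpoints of the boundary parametrization follow by continuity.

\subsection{Identification of the limit}

Sample two independent points of $\bigsqcup_iB_i$ according to the normalized mass. Let $x,y$ be their images in $X$, and $x',y'$ their images in $X'$.

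\begin{lemm}\label{lem:lip}
Almost surely, $d(x,y)\le d'(x',y')$.
\end{lemm}

\begin{proof}
The field of $X'$ and the points $x',y'$ are independent of the unparametrized curve $\eta'$. As a function of them, choose a path $P$ from $x'$ to $y'$ in the open disk whose length is as close to $d'(x',y')$ as we wish. This path avoids $\eta'$ near time $t_\infty$. Let $\mathcal N(\delta)$ be the number of intervals $I=[i\delta,(i+1)\delta]$ such that $\eta'(I)$ meets $P$.

We first bound $\mathcal N(\delta)$. Put $r=\delta^{1/3-\eps}$, and cut $P$ into $O(1/r)$ pieces of length at most $r$. By (C1), each piece has Euclidean diameter $O(r^\chi)$ for some $\chi>0$. By independence, it is hit by $\eta'$ with conditional probability $O(r^{\chi/4})$. So almost surely, for small dyadic $\delta$, at most $r^{-1+\chi/5}$ pieces are hit.

Each interval $I$ contains polynomially many jumps of size comparable to $\delta^{2/3+\eps/2}$, and their bubbles are independent. Hence, almost surely for small $\delta$, each $I$ cuts off a bubble of mass at least $\delta^{4/3+\eps}$ and diameter at most $r$. By Lemma \ref{lem:reg}, $\eta'(I)$ has diameter at most $r$. If $\eta'(I)$ meets $P$, this bubble therefore lies in the ball of radius $3r$ around the start of a piece that is hit. The bubbles are disjoint, so (C1) gives
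\[
\mathcal N(\delta)\,\delta^{4/3+\eps}\le r^{-1+\chi/5}(3r)^{4-\eps}.
\]
For $\eps$ small enough, we conclude that $\mathcal N(\delta)\,\delta^{1/3-\eps}\to0$.

Now travel along $P$. Whenever we are at a point of some $\eta'(I)$ not used before, we jump to the last point of $P$ in $\eta'(I)$. This decomposes the trip into at most $\mathcal N(\delta)$ jumps, and finitely many subpaths of $P$, each inside one bubble.

We reproduce this trip in $X$. A subpath inside a bubble is a path of the same length in $B_i$, and its image under $\iota_i$ is no longer. A jump from $\eta'(s)$ to $\eta'(t)$ is replaced by a jump from $\eta(s)$ to $\eta(t)$, which costs at most $\delta^{1/3-\eps}$ by Lemma \ref{lem:reg}. By \eqref{eq:welld}, consecutive pieces have matching endpoints. Thus
\[
d(x,y)\le\operatorname{length}(P)+\mathcal N(\delta)\,\delta^{1/3-\eps},
\]
and we let $\delta\to0$.
\end{proof}

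\begin{proof}[End of the proof of Proposition \ref{prop:chordal}]
Both $X$ and $X'$ are free Brownian disks with the same perimeter. Hence $d(x,y)$ and $d'(x',y')$ have the same law, and by Lemma \ref{lem:lip} they are equal almost surely.

By continuity and full support, the correspondence $\iota'_i(z)\mapsto\iota_i(z)$ preserves all distances. The bubbles are dense in both spaces, so it extends to a measure-preserving isometry from $X'$ onto $X$. By Lemma \ref{lem:reg}, it sends $\eta'(t)$ to $\eta(t)$ at jump times, and these times are dense. It also matches the two boundary curves, which are covered up to a null set by bubble boundaries. Every subsequential limit is thus the decorated disk of (C2).
\end{proof}

\subsection{The loop ensemble}

\begin{proof}[Proof of Theorem \ref{th:perco}]
The disk is wired. Choose the root side as the active side and a roughly opposite side as the target, change the pairing on the right arc, and run the Dobrushin exploration.

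The path follows true loops, except when it is glued to a side of the initial right arc. This happens when $R$ goes below its past minimum. The excursion that ends at such a time is part of a true loop, which continues into the bubble just cut off. For the true pairing, this bubble has Dobrushin boundary conditions: its old sides are paired around $\ns$ corners and its new sides around $\ps$ corners. Its Dobrushin path closes the loop.

We run these second explorations as well, and call the whole procedure a \emph{round}. After a round, all holes are wired, and the undiscovered loops are exactly the loops of these holes. This is the discrete version of (C3).

For the stable process, each excursion above the infimum ends with a jump strictly across the infimum, and each return to the infimum is a limit of times of strict decrease. So the long excursions of $R$, and the boundary conditions of their bubbles, converge. A short excursion with a small bubble produces a small loop, by Proposition \ref{prop:chordal}. We apply that proposition to the disk and, inductively, to each macroscopic bubble. For every $k$, the disk, the loops found in $k$ rounds and the remaining holes then converge jointly to their counterparts in (C3).

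It remains to show that the holes left after $k$ rounds in the continuum are small. Given their perimeters $\ell_i$, they are free disks. In one round, their areas add up to the area of the disk. Strict superadditivity of $A\mapsto A^{5/4}$ and scaling therefore give
\[
\EE\sum_i\ell_i^{5/2}=\varrho^k\qquad\text{for some }\varrho<1 .
\]
Thus the largest area tends to $0$. By (C1), the boundary of a free disk of perimeter $\ell$ has diameter more than $s$ with probability at most $C_s\ell^{5/2}$. So the largest boundary diameter also tends to $0$. By full support, a set with small mass and small boundary is small. The loops not found in $k$ rounds therefore have small diameter, as $N\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{From the disk to the sphere}

Fix $0<A<B$. Let $\PP_N^\bullet$ be the law $\PP^\bullet$ conditioned on having mass in $[A,B]$ at scale $N$.

\begin{prop}\label{prop:sphere}
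Under $\PP^\bullet_N$, the map and its percolation loops converge to the doubly marked Brownian sphere conditioned on having area in $[A,B]$, decorated by an independent $\CLE$.
\end{prop}

\begin{proof}
Let $\mathcal D_\eps$ be the free pointed disk of perimeter $\eps$, conditioned on having area in $[A,B]$ and decorated by a $\CLE$. By Theorem \ref{th:perco} and a bounded change of measure, $\mathcal D_\eps$ is the limit of the pointed disks of half-perimeter $\lfloor\eps N^2\rfloor$ with the same conditioning.

We first let $\eps\to0$ in the continuum. The hull of (C4) shrinks to a point. So, with probability tending to $1$, we can realize $\mathcal D_\eps$ as the complement of this hull in the conditioned sphere. The conditioning has probability of order $\eps$ for the disk, and (C1) shows that the boundary of $\mathcal D_\eps$ has small diameter for its internal metric. The two metrics are therefore close.

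By (C3), we can couple the loops so that those not touching the hull agree. With high probability, one of these common loops is small and surrounds the hull. Loops do not cross, so all loops that differ lie inside it. Thus $\mathcal D_\eps$ converges to the decorated sphere, and its large loops stay away from its boundary.

In the discrete, the pointed disk consists of $\lfloor\eps N^2\rfloor$ independent slices. Let $N\to\infty$ and then $\eps\to0$. By (S2) and (S3), under the conditioning one slice carries almost all the mass, and its law is close in total variation to $\PP_N^\bullet$. The other slices and the floor have small mass and small labels. Deleting them gives the sphere. By coalescence of rays, this modifies the map only in a small neighbourhood of the boundary. Remark \ref{rem:surgery} concludes the proof.
\end{proof}

\section{Comparison of distances}\label{sec:dist}

Let $\mathbf q$ be regular critical. Suppose that each face carries an independent random metric on its corners, with a rotation invariant law that depends only on its degree. We assume that distinct corners are at distance at least $1$, and adjacent corners at distance exactly $1$.

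A \emph{chain} is a sequence of vertices in which consecutive ones are corners of a common face. Its length is the sum of the corresponding distances. Let $\hat d$ be the resulting metric on the vertices, so that $\hat d\le d$.

\begin{prop}\label{prop:fpp}
There is a constant $c\in(0,1]$ such that, under $\PP_N^\bullet$,
\[
N^{-1}\max_{u,v}\big|\hat d(u,v)-c\,d(u,v)\big|\longrightarrow0\quad\text{in probability.}
\]
\end{prop}

Given the unrooted map, the root edge and $v_*$ are uniform and independent. Moreover $\hat d-cd$ is Lipschitz for $d$, and the limiting measure has full support. So it is enough to treat the pair $(v_0,v_*)$. We write $D=d(v_0,v_*)$ for the depth. It is of order $N$.

\subsection{An a priori bound}

\begin{lemm}\label{lem:apriori}
There is a constant $K$ such that, with $\PP_N^\bullet$-probability tending to $1$, we have $d\le K\max(\hat d,\log^2N)$ for all pairs of vertices.
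\end{lemm}

\begin{proof}
We peel the unpointed Boltzmann sphere. To \emph{close} a vertex lying on a hole, we peel the side on its left until the vertex no longer lies on a hole. Each step closes it with probability at least $w_{p-1}/w_p\ge c_0>0$. Each step reveals a face of degree $2k$ with probability at most $Cq_k(4\sz)^k$, which decays exponentially in $k$.

The endpoints of the root edge form generation $0$ and have mark $1$. We close the vertices generation by generation. If a face of degree $2k$ is revealed while a vertex $v$ is being closed, its new vertices join the next generation, with the mark of $v$ plus $k$. Marks bound the distance to the root vertex. By induction, every vertex joined to the root by a chain of at most $j$ steps is represented in a generation at most $j$.

For small $\lambda>0$, the conditional mean of $\sum e^{\lambda\,\mathrm{mark}}$ over the vertices created while closing $v$ is at most $Ce^{\lambda\,\mathrm{mark}(v)}$. So, for $K$ large, some mark in the first $j$ generations exceeds $Kj$ with probability at most $e^{-j}$. Sum over $j\ge\log^2N$. Re-rooting, pointing and conditioning only cost polynomial factors in $N$.
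\end{proof}

\subsection{The time constant}

To \emph{reveal down to level $h$} means to replace, repeatedly, each slice with top larger than $h$ by its face and its sub-slices. The remaining slices are \emph{pending} at level $h$. Given what has been revealed, they are independent Boltzmann slices. They meet the revealed part only at labels at most $h$. By (S1), one slice produces at most one pending slice on average.

For a large integer $r$, set
\[
\eps=\tfrac1{100},\qquad w=\lceil r^{2+\eps}\rceil,\qquad \rho=\lceil r^{1-\eps}\rceil,\qquad J=\lceil\log^2r\rceil .
\]
Among polynomially many faces, all degrees are at most $2J$ with probability $1-O(r^{-\infty})$. We neglect the opposite event from now on.

A \emph{row at level $h$} is a sequence of independent Boltzmann slices with given tops in $[h-J,h]$. It is \emph{flat} if all the tops equal $h$. The slices pending at level $h$ form such a row.

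Consider a row with $w$ slices on each side of a distinguished ray, and reveal it down to level $h-2\rho$. Let $X_r$ be the least length of a chain that:
\begin{itemize}
\item starts on the distinguished ray at label $h-3\rho$;
\item moves in the pending slices, along the rays issued from their bases, or along the distinguished ray;
\item stops when its label is at most $h-r$ for the first time.
\end{itemize}
Then $X_r\le r-3\rho$. Let $m(r)$ be the mean of $X_r$ for a flat row.

\begin{lemm}\label{lem:tv}
For large $r$, the law of $X_r$ in any row is within total variation distance $r^{-1/3}$ of its law in a flat row.
\end{lemm}

\begin{proof}
By (S1), with probability $1-O(r^{-\infty})$, all labels in the first $r$ generations of all the trees are within $\rho/2$ of $h$. In that case $X_r$ is determined by the ordered list of the nodes of generation $r$ whose slices have depth at least $\rho$, recorded with their tops, their slices and their trees.

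Let $p_\rho=O(\rho^{-2})$ be the probability of depth at least $\rho$. For one tree with top $h-j$, the intensity of the list is the product of the law of $h-j+S_r$ and of the law of a slice restricted to depth at least $\rho$. The mean number of pairs of entries is $O(rp_\rho^2)$. The laws of $S_r$ and $S_r-j$ are at total variation distance $O(j/\sqrt r)$. Changing the top of one tree therefore changes the law of its list by $O(p_\rho J/\sqrt r+rp_\rho^2)$. The sum over the $2w$ trees is $o(r^{-1/3})$.
\end{proof}

\paragraph{A greedy descent.} Start on a ray at a level $h_0$, and put $h_i=h_0-ir$. At stage $i$, reveal down to level $h_i$. The \emph{window} consists of the $w$ pending slices on each side of the current ray. If there are $2w$ such slices, the stage is \emph{good}: we go down the ray to label $h_i-3\rho$ and follow an optimal chain for $X_r$ in the window. Otherwise we go down the ray to label $h_{i+1}$.

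A chain stopped at its first label at most $h_{i+1}$ cannot enter a slice pending at level $h_{i+1}$. So the chain, and the ray on which it ends, are determined by what is revealed down to that level. Each stage costs at most $r$. By Lemma \ref{lem:tv}, the conditional mean cost of a good stage is at most
\begin{equation}\label{eq:stage}
m(r)+4r^{1-\eps}.
\end{equation}

\begin{lemm}\label{lem:const}
There is a constant $c\in[0,1]$ such that $m(r)/r\to c$ and $X_r/r\to c$ in probability, uniformly over rows.
\end{lemm}

\begin{proof}
Let $r^2\le r'\le r^4$. Take the flat row at level $0$ that defines $X_{r'}$, and extend it on both sides by infinitely many independent slices. Run the descent with parameter $r$ along the distinguished ray, from the starting level of $X_{r'}$ down to level $-r'$. All the stages are good. The resulting chain is allowed for $X_{r'}$, unless some window uses a slice of the extension.

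Call a slice \emph{deep} if its apex has label at most $-2r'$. By (S3), each half of the original row contains at least $c_0r'^{\,\eps}$ deep slices, with probability $1-O(r^{-\infty})$. Follow in each of them the line of descent of its apex. This line provides a deep pending slice at every stage. The current ray can cross the line only at a stage when that slice is in the window. So, to reach the extension, the windows must contain at least $c_0r'^{\,\eps}$ deep slices in total. The mean of this total is $O\big((r'/r)\,w\,r'^{-2}\big)$. The extension is therefore reached with probability $O(r/r')$.

By \eqref{eq:stage}, we obtain
\[
\frac{m(r')}{r'}\le\frac{m(r)}r+Cr^{-\eps}.
\]
By iteration, this inequality extends to all $r'\ge r^2$, with a larger constant. Hence $m(r)/r$ has a limit $c$.

Azuma's inequality applied to the stages shows that $X_{r'}\le(c+o(1))r'$ with probability tending to $1$. Since $X_{r'}/r'$ is bounded and its mean tends to $c$, it converges to $c$ in probability. Lemma \ref{lem:tv} gives the uniformity.
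\end{proof}

\subsection{Proof of Proposition \ref{prop:fpp}}

The conditioning that defines $\PP_N^\bullet$ has probability of order $N^{-2}$. In the sphere, the pending slices are arranged cyclically.

\paragraph{Upper bound.} Run the descent from $v_0$ with $r=\lfloor\sqrt N\rfloor$, and fix $\delta>0$. Consider the first stage below level $-\delta N$ that is not good. By (S3), the probability under $\PP^\bullet$ that this stage has a pending slice, and that the map goes $\delta N$ levels deeper, is at most
\[
C(\delta N)^{-2}\cdot w\,(\delta N)^{-2}=o(N^{-2}).
\]
So, under $\PP_N^\bullet$, all the stages between levels $-\delta N$ and $-D+\delta N$ are good with high probability. The error in Azuma's inequality is $O(N^{-\infty})$ and survives the conditioning. By \eqref{eq:stage},
\[
\hat d(v_0,v_*)\le cD+2\delta N+o(N).
\]
Together with Lemma \ref{lem:apriori}, this also shows that $c>0$.

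\paragraph{Lower bound.} Suppose that $\hat d(v_0,v_*)\le(c-2\delta)D$ with probability bounded away from $0$, along a subsequence. Take $r=\lfloor\xi N\rfloor$, where $\xi$ will be small, and consider a shortest chain from $v_0$ to $v_*$.

For each level $h=-ir$, we extract a piece of this chain. It ends at the first vertex with label at most $h-r$. It starts at the last earlier vertex that belongs to a face revealed down to level $h-2\rho$. These pieces do not overlap. Choose $\delta'>0$ small, and $\xi$ much smaller than $\delta'$. Then, still with probability bounded below, there is a level $h\in[-D+\delta'N,-\delta'N]$ whose piece has length at most $(c-\delta)r$. We call it a \emph{shortcut}. Its first vertex $z$ lies on the boundary of a slice pending at level $h-2\rho$. By Lemma \ref{lem:apriori}, the shortcut stays within $d$-distance $Kr$ of $z$.

For fixed $\xi$, we may restrict to a bounded number of levels $h$. For each of them, the row at level $h$ is non-empty with $\PP^\bullet$-probability $O(N^{-2})$. So events of small conditional probability given this row's tops remain unlikely under $\PP_N^\bullet$. The mean number of slices in the row is at most $1$. With high probability it therefore has at most $A'N^2$ slices, for $A'$ large. We split it into blocks of at most $\beta N^2$ consecutive slices, and \emph{mark} the $O(A'/\beta)$ rays separating the blocks.

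Call a slice pending at level $h-2\rho$ \emph{long} if it reaches label $h-\delta r/8$. Consider one slice of the row at level $h$. By (S1) and (S3), the mean number of long slices that it contains is at most $(1+o(1))C(\delta r/8)^{-2}$. The probability that it contains one is at least $(1-o(1))C(\delta r/8)^{-2}$, with the same constant. So it contains two with probability $o(N^{-2})$. For $\beta$ small, each block then contains at most one long slice with high probability. On this event,
\begin{equation}\label{eq:merge}
\text{every ray of the row at level }h-2\rho\text{ meets a marked ray by label }h-\delta r/8 .
\end{equation}

We claim that the shortcut avoids some marked ray. Otherwise, by \eqref{eq:merge}, all the vertices at which the faces revealed down to level $h-2\rho$ meet the pending slices lie within distance $O(r)$ of $z$. A ball of radius $O(\xi N)$, at distance of order $\delta'N$ from both $v_0$ and $v_*$, would then separate these two vertices. The probability of this event tends to $0$ with $\xi$, by Proposition \ref{prop:sphere}, since the Brownian sphere is a topological sphere \cite{LGP}.

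Cut the cyclic row along a marked ray that the shortcut avoids. By \eqref{eq:merge}, we can reach $z$ from a marked ray at label $h-3\rho$ by moving along two rays, at cost at most $\delta r/4$. Complete the linear row by independent slices, so that there are $w$ slices on each side of this second marked ray. This is possible since $A'N^2=o(w)$. In the row so obtained, $X_r\le(c-3\delta/4)r$.

There are boundedly many choices for the level and for the two marked rays. By Lemma \ref{lem:const}, each choice succeeds with probability tending to $0$. This contradiction proves the proposition. \qed

\section{Ising triangulations (proof of Theorem \ref{th:main})}\label{sec:final}

We return to the weights $\mathbf q$ of Section \ref{sec:enum}. Under $\PP^\bullet$, we now colour the two vertex classes of the pointed sphere $G$ by a fair coin, and fill its faces as in Proposition \ref{prop:gasket}. This gives a triangulation $\bT$ with a marked frustrated component $G$, and a marked edge and vertex in $G$. The probability of such an object is proportional to the Ising weight of $\bT$.

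Let $\operatorname{fr}(\bT)$ be the number of frustrated edges. For a nonnegative function $\Phi$ of the unrooted triangulation and one of its frustrated components, counting the ways of rooting gives
\begin{equation}\label{eq:reroot}
\EE\sum_{G}\Phi(\bT,G)=\kappa_0\,\EE^\bullet\Big[\frac{\operatorname{fr}(\bT)}{|E(G)|\,|V(G)|}\,\Phi(\bT,G)\Big],
\end{equation}
where $\kappa_0$ is a constant.

\subsection{Size in a window}

\begin{prop}\label{prop:window}
We have $\PP^\bullet(|\bT|\ge n)\sim2\kappa_1n^{-1/2}$ for some $\kappa_1>0$. Fix $\gamma>0$, and condition on $|\bT|\in I_n=[n,(1+\gamma)n]$. Then:
\begin{itemize}
\item the ratios of $|E(G)|$, $|V(G)|$ and $\operatorname{fr}(\bT)$ to $|\bT|$ tend in probability to positive constants $\alpha_E,\alpha_V,\alpha_{\rm fr}$;
\item all other frustrated components have $o(n)$ edges;
\item the convergence of Theorem \ref{th:main} holds, with $n$ replaced by $|\bT|$ in the normalization.
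\end{itemize}
\end{prop}

\begin{proof}
Give each internal node of the tree of $G$ a \emph{cost}, equal to half the number of triangles of its filling. The total cost is $|\bT|$. Costs are independent given the tree, and have finite mean by Proposition \ref{prop:nested}(i).

By (S2) and truncation, given that there are $m$ nodes, the partial sums of the costs in depth-first order are asymptotically linear. The same holds for the numbers of vertices and of frustrated edges of $\bT$ attached to the nodes. In particular, every filling has size $o(m)$. By Wald's identity,
\[
\PP^\bullet\big(m\le\eps n,\ |\bT|\ge n\big)\le C\sqrt{\eps/n}.
\]
So conditioning on $|\bT|\in I_n$ is asymptotically the same as conditioning on $m\in\alpha_EI_n$. This gives the tail estimate and the first two points.

By Proposition \ref{prop:nested}(ii) and (S2), the largest diameter of a filling is $o(m^{1/4})$. Hence $\bT$ is close to $G$ equipped with the graph distance of $\bT$, and the interfaces contained in fillings are negligible. This distance is of the form $\hat d$ considered in Section \ref{sec:dist}. By Proposition \ref{prop:fpp}, it is close to $c\,d$.

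Nodes that are close in depth-first order are close in $G$, by coalescence of rays and continuity of the snake. The linearity of partial sums therefore shows that the normalized vertex measure of $\bT$ is close to the normalized edge measure of $G$. Finally, the interfaces that cross $G$ are its percolation loops, by Proposition \ref{prop:gasket}. We conclude by Proposition \ref{prop:sphere} and scaling.
\end{proof}

\subsection{Fixed size}

\begin{lemm}\label{lem:local}
There are events $\mathcal G_n\subset\{|\bT|=n\}$, with $\PP^\bullet(\mathcal G_n)\sim\kappa_1n^{-3/2}$, such that the three conclusions of Proposition \ref{prop:window} hold conditionally on $\mathcal G_n$. We may assume that the first two hold uniformly on $\mathcal G_n$.
\end{lemm}

\begin{proof}
We take limits in the order $n\to\infty$, $\gamma\to0$, $\eps\to0$, $A\to\infty$, $\delta\to0$.

Explore the nodes and their fillings in depth-first order, until the accumulated cost reaches $(1-\eps)n$. Let $\mathcal F$ be the information obtained, and $K$ the number of slices left. Let $\mathcal E\in\mathcal F$ be the event that:
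\begin{itemize}
\item the accumulated cost is at most $(1-\eps/2)n$;
\item $K/\sqrt{\eps n}\in[1/A,A]$;
\item the floor of the remaining slices has labels of modulus at most $\delta n^{1/4}$.
\end{itemize}
By (S2) and the linearity of costs, $\mathcal E$ has probability tending to $1$ given $|\bT|\in I_n$.

The total costs of the remaining slices are i.i.d., have span $1$, and have a regularly varying tail of index $1/2$. By Gnedenko's local limit theorem, their sum equals $j$ with probability $K^{-2}(\mathsf g(j/K^2)+o(1))$, where $\mathsf g$ is continuous and positive on $(0,\infty)$. Uniformly on $\mathcal E$, we thus have
\[
\PP^\bullet(|\bT|=n\mid\mathcal F)=\frac{1+o(1)}{\gamma n}\,\PP^\bullet(|\bT|\in I_n\mid\mathcal F).
\]
It follows that $\PP^\bullet(\mathcal E,|\bT|=n)=(1+o(1))\kappa_1n^{-3/2}$. It also follows that we can couple the law given $\mathcal E\cap\{|\bT|=n\}$ with the law given $|\bT|\in I_n$, so that the explored parts agree with probability tending to $1$.

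Call a remaining slice \emph{bad} if its labels move by more than $\delta n^{1/4}$, or if it has cost at most $2n$ and contains a filling of diameter more than $\delta n^{1/4}$. By (S2), (S3) and Proposition \ref{prop:nested}(ii), a slice is bad with probability $O(\delta^{-2}n^{-1/2})$. Split the remaining slices into two halves. By the local limit theorem, conditioning on the total cost multiplies the law of either half by at most a constant $C_A$. Under both laws, a bad slice therefore exists with probability at most $C_A'\sqrt\eps/\delta^2+o(1)$.

If there is no bad slice, then by coalescence of rays the two triangulations differ only within distance $O(\delta n^{1/4})$ of the root, and only in $O(\eps n)$ triangles. Under the second law, large loops avoid this neighbourhood with high probability. Indeed, the root is a uniform edge of $G$, and $\CLE$ loops carry no mass. Remark \ref{rem:surgery} transfers the conclusions of Proposition \ref{prop:window} to the first law. A diagonal choice of the parameters defines $\mathcal G_n$.
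\end{proof}

\subsection{Forgetting the marks}

\begin{lemm}\label{lem:root}
Consider $\bT_n^\nu$ with no condition on its root edge, with a frustrated root edge, or with a $\ps\ps$ root edge. Up to rooting and a global spin flip, the total variation distances between these three laws tend to $0$.
\end{lemm}

\begin{proof}
The explicit expression of $t_\nu$ shows that it is analytic on $(0,\nu_c)$, and that $\nu t_\nu$ is not constant. Differentiability of the free energy implies that the proportion of monochromatic edges converges in probability to $-\nu\,\partial_\nu\log t_\nu$.

This limit is at least $1/3$, because every triangle has a monochromatic side. It is nondecreasing in $\nu$, by convexity. If it were equal to $1$ somewhere, analyticity would make $\nu t_\nu$ constant. So it lies in $(0,1)$. Conditioning on the type of the root edge therefore multiplies the law by a density that tends to $1$ in $L^1$.
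\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:root}, we may work under $\PP(\,\cdot\mid|\bT|=n)$. Put
\[
\kappa'=\kappa_0\kappa_1\,\frac{\alpha_{\rm fr}}{\alpha_E\,\alpha_V}.
\]
Let $\Phi\ge0$ be a bounded continuous function of the rescaled decorated space. On $\mathcal G_n$, the component $G$ is the unique largest one. So \eqref{eq:reroot} and Lemma \ref{lem:local} give
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}\ n^{5/2}\,\EE\big[\Phi(\bT);\,|\bT|=n\big]\ \ge\ \kappa'\,\EE\,\Phi(\mathcal S,d,\mu,\Gamma).
\end{equation}

We claim that the constant $\kappa$ of \eqref{eq:Zn} satisfies $\kappa\le\kappa'$. By Proposition \ref{prop:nested}(iii) and \eqref{eq:reroot},
\[
\PP(n\le|\bT|\le2n)\le C\eps^{1/2}n^{-3/2}
+\kappa_0\,\EE^\bullet\Big[\frac{\operatorname{fr}(\bT)}{|E(G)||V(G)|};\ n\le|\bT|\le2n,\ |E(G)|\ge\eps n\Big].
\]
In the last expectation, the ratio is $O_\eps(1/n)$ outside an event of exponentially small probability. By Proposition \ref{prop:window}, the last term is therefore at most $(1+o(1))\sum_{j=n}^{2n}\kappa'j^{-5/2}$. Comparing with \eqref{eq:Zn} and letting $\eps\to0$ proves the claim.

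Dividing \eqref{eq:liminf} by \eqref{eq:Zn}, we get
\[
\liminf_{n\to\infty}\EE\big[\Phi(\bT)\,\big|\,|\bT|=n\big]\ge\EE\,\Phi(\mathcal S,d,\mu,\Gamma).
\]
Applying this inequality to $\Phi$ and to $\sup\Phi-\Phi$ completes the proof.
\end{proof}

\section*{Table of notations}

\begin{tabular}{ll}
$a,\ b$ & weights of monochromatic and bichromatic triangles\\
$\bT_p,\ \bM_p,\ w_p$ & alternating disk, its frustrated component, their partition function\\
$\Theta_k,\ q_k$ & weights of thick $k$-gons and of faces of degree $2k$\\
$\pi,\ \theta$ & offspring law of slices, step law of peeling\\
$\PP,\ \PP^\bullet$ & laws of the rooted triangulation and of the pointed sphere\\
$Z=(L,R)$ & left and right boundary lengths\\
$d,\ \hat d$ & distance in the component, distance using the fillings
\end{tabular}

\end{document}
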